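\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tor}{Tor}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\dv}{div}
\newcommand{\bn}{\overline{\nabla}}
\newcommand{\bRc}{\overline{\mathrm{Rc}}}
\newcommand{\db}{\bar{\partial}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\A}{\mathcal{A}}

\begin{document}
\title{A Sharp Sphere Theorem in subRiemannian geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{53C17, 53C21, 53D10, 57R57}
\keywords{SubRiemannian geometry, curvature, torsion, Bochner formula, sphere theorem, tight contact structure, Seiberg-Witten equations}

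\begin{abstract}
For a closed contact subRiemannian $3$-manifold, we consider the horizontal curvature $K$ and the torsion $A$ of the canonical connection. We show that if $K\geq k>0$ and $|A|\leq k/4$, then the fundamental group is finite and the universal cover is the $3$-sphere with its standard contact structure. In Riemannian terms, the same conclusion holds for every contact metric whose scalar curvature is at least $6$, the value for the round sphere. We need no upper bound on the curvature and no bound on derivatives of the torsion. The proof combines a Bochner formula for the curl operator with the Seiberg-Witten equations on a symplectic manifold with a conical singularity. Finally we construct examples on $S^1\times S^2$ and on overtwisted spheres, which show that the constants $1/4$ and $6$ are optimal for each half of the conclusion.
\end{abstract}

\maketitle

\section{Introduction}

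A central theme of Riemannian geometry is that positive curvature restricts topology. By Myers' theorem a closed manifold of positive Ricci curvature has finite fundamental group, and in dimension three Hamilton \cite{Hamilton} showed that its universal cover is the sphere. A subRiemannian manifold carries a second topological object, its horizontal bundle, and a subRiemannian sphere theorem ought to identify this as well. This is a real issue already for contact structures on $S^3$. By the work of Eliashberg (\cite{El89}, \cite{El92}), the standard structure is the only tight one, and there are infinitely many overtwisted ones.

A good deal is known about subRiemannian analogues of Myers' theorem. Baudoin and Garofalo \cite{BG} proved one for manifolds with transverse symmetries. Hladky \cite{Hladky} expressed their curvature condition through a canonical connection, for which the symmetry assumption, called strict normality, is the vanishing of part of the torsion. He conjectured that the subRiemannian Ricci curvature should continue to govern such theorems when the manifold is only close to strictly normal. Compactness criteria that allow torsion can be found in \cite{Rumin}, \cite{BW} and \cite{ABR}, and curvature-dimension inequalities for general Riemannian foliations in \cite{BY}. These criteria involve covariant derivatives of the torsion, and they do not identify the horizontal bundle.

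The contact structure itself has mostly been studied through the Riemannian curvature of an adapted metric, following Chern and Hamilton \cite{CH}. The contact sphere theorem of Etnyre, Komendarczyk and Massot \cite{EKM} says that the universal cover is the standard contact sphere if the sectional curvature is positive and $4/9$-pinched. Ge and Huang \cite{GH} improved the constant to $1/4$. Estimates for the size of tight neighborhoods of Reeb orbits in terms of subRiemannian curvatures are given in \cite{ABBR}.

In this paper, we determine how far from strictly normal a closed contact subRiemannian $3$-manifold of positive curvature may be before its topology can change. Let $K$ and $A$ be the horizontal curvature and the torsion of the canonical connection, normalized as in section 2. We shall prove (Theorem \ref{T:sphere}) that if
\[ K\geq 4\sigma+\frac{|A|^2}{\sigma}\qquad\text{for some constant }\sigma>0, \]
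then the fundamental group is finite and the universal cover is contactomorphic to the standard sphere. This applies whenever $K\geq k>0$ and $|A|\leq k/4$. For $\sigma=1$ the hypothesis says exactly that the adapted Riemannian metric has scalar curvature at least $6$. Thus there is a contact sphere theorem whose only assumption is a lower bound on \emph{scalar} curvature. If either of the constants $1/4$ and $6$ is relaxed by any amount, then there are examples with infinite fundamental group and also overtwisted examples on $S^3$ (Theorem \ref{T:sharp}).

The main step is the proof of tightness. An overtwisted manifold is the link of a conical singularity in a compact symplectic $4$-manifold whose topology would be impossible if the singularity were absent. We show that under our hypothesis the Seiberg-Witten equations behave as though it were absent. The outline of this argument comes from Taubes' nonvanishing theorem \cite{Taubes} and from the neck stretching of Kronheimer and Mrowka \cite{KM94}. The equations were applied to contact structures in \cite{KM97} and \cite{MR} using the large end of the cone, where the curvature decays. We work at the vertex, where the curvature and torsion enter at leading order. The new ingredients are the two estimates which control the vertex, Theorem \ref{T:gap} and Lemma \ref{L:identity}.

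In section 2 we recall the canonical connection and compare it with the Levi-Civita connection. In section 3 we prove a Bochner formula for eigenforms of the curl operator and deduce that the fundamental group is finite. In section 4 we develop the linear analysis on the symplectic cone. In section 5 we study the Seiberg-Witten equations and prove tightness. In section 6 we deduce the sphere theorem and show that it is sharp.

\section{Contact subRiemannian manifolds and the Canonical Connection}

All manifolds and structures are smooth.

\begin{definition}
A contact subRiemannian $3$-manifold is a connected $3$-manifold $M$ with an oriented contact plane field $HM$ and an inner product $\langle\cdot,\cdot\rangle$ on $HM$.
\end{definition}

Let $J$ be the positive rotation of $HM$ through a right angle. There is a unique $1$-form $\theta$ with kernel $HM$ such that
\[ d\theta(X,Y)=2\langle JX,Y\rangle,\qquad X,Y\in HM. \]
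Let $T$ be its Reeb field. We extend the inner product to the Riemannian metric $g$ for which $T$ is a unit normal to $HM$, and we orient $M$ by $\theta\wedge d\theta$. Then
\begin{equation}\label{E:adapted}
|\theta|=1,\qquad *d\theta=2\theta .
\end{equation}
Conversely, every pair $(g,\theta)$ satisfying \eqref{E:adapted} arises in this way. Such a $g$ is called a contact metric (\cite{CH}, \cite{Blair}). Up to a constant factor, these are the compatible metrics of \cite{EKM}.

We let $\nabla$ be the basic connection of \cite{Hladky} for the vertical bundle spanned by $T$. In this setting it is the Tanaka-Webster connection. It makes $g$, $T$ and $J$ parallel, and for horizontal $X,Y$ its torsion is
\[ \tor(X,Y)=d\theta(X,Y)T,\qquad \tor(T,X)=AX. \]
Here $A$ is the symmetric trace-free endomorphism of $HM$ with $2\langle AX,Y\rangle=(\mathcal L_Tg)(X,Y)$. Throughout, $E_1$ and $E_2=JE_1$ will be a local orthonormal frame for $HM$.

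\begin{definition}
The horizontal curvature is $K=\langle R(E_1,E_2)E_2,E_1\rangle$, where $R$ is the curvature of $\nabla$. We denote the eigenvalues of $A$ by $\pm|A|$, so that $|AX|=|A||X|$.
\end{definition}

Thus $R(E_1,E_2)=-KJ$ on $HM$, the subRiemannian Ricci curvature is $K\langle\cdot,\cdot\rangle$ on $HM$, and $M$ is strictly normal if and only if $A=0$.

\begin{remark}\label{R:scale}
If the inner product on $HM$ is multiplied by a constant $\sigma>0$, then $\theta$ is multiplied by $\sigma$, while both $K$ and $|A|$ are divided by $\sigma$.
\end{remark}

The comparison with the Levi-Civita connection $\bn$ of $g$ is well known, see \cite{CH} or section 5 of \cite{Hladky}.

\begin{lemma}\label{L:scalar}
The Ricci curvature $\bRc$ and scalar curvature $S$ of $g$ satisfy
\[ \bRc(T,T)=2-2|A|^2,\qquad S=2K-2-2|A|^2 . \]
\end{lemma}

\begin{proof}
We have $\bn_TT=0$ and $\bn_XT=(J+A)X$ for horizontal $X$. The projection of $\bn$ to $HM$ is $\nabla+\theta\otimes J$. The Gauss equation therefore gives the sectional curvature of $HM$ as $K-2-\det(J+A)=K-3+|A|^2$. The trace of the Riccati equation along $T$ gives $\bRc(T,T)=-\operatorname{tr}(J+A)^2=2-2|A|^2$. The scalar curvature is twice the sum of these two quantities.
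\end{proof}

Our basic hypothesis will be
\begin{equation}\label{E:hyp}
K\geq 4+|A|^2,\qquad\text{or equivalently}\qquad S\geq 6 .
\end{equation}

\begin{example}
The unit sphere in $\mathbb C^2$ with its complex tangent lines is the standard contact sphere. Here $g$ is the round metric, $K=4$, $A=0$ and $S=6$.
\end{example}

\begin{example}\label{X:toric}
Let $m(z)>0$ and $Q(z)$ be functions on an interval $I$. Let $\theta$ and $\zeta$ be linearly independent combinations of $dx$ and $dy$, with coefficients depending only on $z$, which satisfy
\begin{equation}\label{E:toric}
\theta'=2m\,\zeta,\qquad \zeta'=-\frac{2Q}{m}\,\theta .
\end{equation}
On $I\times\R^2$ set $e^1=dz$ and $e^2=m\zeta$, and declare these to be an oriented orthonormal coframe for $\ker\theta$. Then $d\theta=2e^1\wedge e^2$, and the dual frame satisfies
\[ [E_1,E_2]=-\frac{m'}{m}E_2-2T,\qquad [T,E_1]=-2QE_2,\qquad [T,E_2]=0. \]
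It follows that $AE_1=QE_2$, $AE_2=QE_1$ and $\langle\nabla E_1,E_2\rangle=(m'/m)e^2-Q\theta$. Hence
\[ K=2Q-\frac{m''}{m},\qquad |A|=|Q| . \]
\end{example}

Finally, recall that $HM$ is overtwisted if some embedded disc is tangent to $HM$ at every point of its boundary. Otherwise it is tight.

\section{The Curl Operator and a Bochner Formula}

In this section $M$ is closed. We write $\|\cdot\|$ for the $L^2$ norm and $(\cdot,\cdot)$ for the real $L^2$ inner product, and we identify vectors with $1$-forms using $g$. The horizontal gradient of a function $f$ is $\nabla_0f$. For a horizontal vector field $w$ we set $w_{ij}=\langle\nabla_{E_i}w,E_j\rangle$ and
\[ \dv w=w_{11}+w_{22},\qquad \rot w=w_{12}-w_{21}=-\dv (Jw), \]
\[ |\Sigma w|^2=(w_{11}-w_{22})^2+(w_{12}+w_{21})^2 . \]
Here $\dv w$ is also the Riemannian divergence of $w$, and $T$ is divergence free.

Every $1$-form can be written as $u=f\theta+w$ with $w$ horizontal. Let $\curl=*d$. From $du(X,Y)=(\nabla_Xu)(Y)-(\nabla_Yu)(X)+u(\tor(X,Y))$ we obtain
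\begin{equation}\label{E:curl}
\curl u=(\rot w+2f)\,\theta+J(\nabla_Tw+Aw-\nabla_0f),\qquad \dv u=\dv w+Tf .
\end{equation}
In particular, $\curl df=0$ gives the commutation rule
\begin{equation}\label{E:commute}
\nabla_T\nabla_0f=\nabla_0Tf-A\nabla_0f .
\end{equation}

\begin{lemma}\label{L:horizontal}
For every horizontal vector field $w$,
\[ \int_M K|w|^2+2(Jw,\nabla_Tw)+\frac12\|\Sigma w\|^2=\frac12\|\dv w\|^2+\frac12\|\rot w\|^2 . \]
\end{lemma}

\begin{proof}
The $1$-form $\lambda=\langle Jw,\nabla w\rangle$ satisfies $d\lambda(E_1,E_2)=2\det(w_{ij})-K|w|^2$. Since $\int\theta\wedge d\lambda=\int d\theta\wedge\lambda$, the integral of this function is $2\int\lambda(T)$. Now use $4\det(w_{ij})=(\dv w)^2+(\rot w)^2-|\Sigma w|^2$.
\end{proof}

As in \cite{BG} and \cite{Hladky}, we shall combine this horizontal formula with a vertical one. We arrange the integrations by parts so that $A$ is never differentiated.

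\begin{lemma}[Bochner Formula]\label{L:bochner}
Suppose that $u=f\theta+w$ satisfies $\curl u=\nu u$ and $\dv u=0$, where $\nu$ is a constant. Set $p=\nabla_0f-Aw$ and $b=3-\frac54\nu$. Then
\begin{multline*}
\int_M\Big(K-4-|A|^2+3\nu-\frac{25}{12}\nu^2\Big)|w|^2+\frac12\|\Sigma w\|^2+\frac14\|Tf\|^2\\
+\frac34\Big\|p+\frac{2b}{3}Jw\Big\|^2+\frac14\big\|Aw+2(b-2)Jw\big\|^2=0 .
\end{multline*}
\end{lemma}

\begin{proof}
By \eqref{E:curl} the hypotheses are
\begin{equation}\label{E:system}
\rot w=(\nu-2)f,\qquad \dv w=-Tf,\qquad \nabla_0f=\nabla_Tw+Aw+\nu Jw .
\end{equation}
Set $F=(2-\nu)\|f\|^2$. Then $(Jw,\nabla_0f)=(f,\rot w)=-F$, and so
\begin{equation}\label{E:F}
F=-(Jw,Aw)-(Jw,p).
\end{equation}
The last equation of \eqref{E:system} gives $(Jw,\nabla_Tw)=-F-(Jw,Aw)-\nu\|w\|^2$. Thus Lemma \ref{L:horizontal} becomes
\begin{equation}\label{E:B1}
\int K|w|^2+\frac12\|\Sigma w\|^2=\frac12\|Tf\|^2+\Big(3-\frac\nu2\Big)F+2(Jw,Aw)+2\nu\|w\|^2 .
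\end{equation}
Next, \eqref{E:commute} implies that
\[ (\nabla_0f,\nabla_Tw)=-(\nabla_0Tf,w)+(A\nabla_0f,w)=-\|Tf\|^2+(\nabla_0f,Aw). \]
Pairing the last equation of \eqref{E:system} with $\nabla_0f$ now gives the vertical formula
\begin{equation}\label{E:B2}
\|Tf\|^2=\|Aw\|^2-\|p\|^2-\nu F .
\end{equation}
We add $\frac34$ of \eqref{E:B2} to \eqref{E:B1} and eliminate $F$ using \eqref{E:F}. The result is
\begin{multline*}
\int K|w|^2+\frac12\|\Sigma w\|^2+\frac14\|Tf\|^2\\
=\frac34\|Aw\|^2+(2-b)(Jw,Aw)-\frac34\|p\|^2-b(Jw,p)+2\nu\|w\|^2 .
\end{multline*}
It remains to complete the two squares and to note that $(b-2)^2+\frac13b^2+2\nu=4-3\nu+\frac{25}{12}\nu^2$.
\end{proof}

\begin{theorem}\label{T:gap}
If $M$ is closed and satisfies \eqref{E:hyp}, then the operator $\curl$ on divergence free $1$-forms has no eigenvalue in $[0,1]$. In particular $b_1(M)=0$.
\end{theorem}

\begin{proof}
Let $u$ be as in Lemma \ref{L:bochner}. If $0<\nu\leq1$ then $3\nu-\frac{25}{12}\nu^2>0$. Hence $w=0$, and then $f=0$ by \eqref{E:system}.

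If $\nu=0$ then every term in the formula vanishes, so
\[ \Sigma w=0,\qquad Tf=0,\qquad (A+2J)w=0,\qquad \nabla_0f=-4Jw . \]
Together with \eqref{E:system}, the first two equations say that $\nabla_Xw=-fJX$ for all horizontal $X$. At a point where $f^2$ is maximal, the last equation shows that $w=0$. Differentiating the third equation at that point gives $f\,(A+2J)J=0$. But $A+2J\neq0$ as $A$ is symmetric. Thus $f\equiv0$, and so $w\equiv0$.
\end{proof}

\begin{corollary}\label{C:finite}
If $M$ is closed and satisfies \eqref{E:hyp}, then $\pi_1(M)$ is finite and the universal cover of $M$ is diffeomorphic to $S^3$.
\end{corollary}

\begin{proof}
A closed orientable $3$-manifold of positive scalar curvature is a connected sum of spherical space forms and copies of $S^1\times S^2$ (\cite{GL}, \cite{Perelman}). Thus $\pi_1(M)$ is a free product of finitely many finite and infinite cyclic groups, and so it has a free subgroup of finite index. The corresponding cover is closed and satisfies \eqref{E:hyp}. By Theorem \ref{T:gap} the free subgroup is trivial. The cover is therefore simply connected, and it is $S^3$ by the same classification.
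\end{proof}

\section{Analysis on the Symplectic Cone}

Throughout this section $M$ is closed and satisfies \eqref{E:hyp}. The cone over $M$ is $(0,1]\times M$, with radial coordinate $\rho$ and with the symplectic form and metric
\[ \omega=\tfrac12\,d(\rho^2\theta),\qquad G=d\rho^2+\rho^2g . \]
By \eqref{E:adapted}, $\omega$ is self-dual with $|\omega|^2=2$, so the cone is almost K\"ahler. Its scalar curvature is
\begin{equation}\label{E:s}
s=\rho^{-2}(S-6)\geq0 .
\end{equation}

\begin{definition}
A capped cone over $M$ is a simply connected almost K\"ahler $4$-manifold $(Z,\omega,G)$ without boundary, which is the union of the cone and a compact manifold glued along $\{1\}\times M$.
\end{definition}

The vertex is not a point of $Z$. We extend $\rho$ by $1$ outside the cone and let $Z_0$ be the compact set $\{\rho\geq\frac12\}$. From now on $\bn$ and $s$ are the Levi-Civita connection and scalar curvature of $G$. We use the Hilbert spaces $\W$ of functions or forms on $Z$ for which
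\[ \|u\|_\W^2=\|\bn u\|^2+\|u/\rho\|^2<\infty . \]

We record some elementary properties of these spaces. Put $t=\log\rho$. Over the cone, the norms of $u$ in $\W$ and in $L^4$ are equivalent to the norms of $\rho u$ in $W^{1,2}$ and in $L^4$ on the half-cylinder $(-\infty,0]\times M$. It follows that compactly supported smooth sections are dense in $\W$ and that $\W\subset L^4$. Multiplication by a fixed $L^4$ section is a compact operator $\W\to L^2$, as we see by approximating the section by compactly supported ones. Density also gives
\begin{equation}\label{E:stokes}
\int_Z da\wedge\xi=0\qquad\text{for $1$-forms $a\in\W$ and closed $2$-forms $\xi\in L^2$}.
\end{equation}
In particular $\|da\|^2=2\|d^+a\|^2$, and this remains true if $G$ is changed on a compact set. Finally, Hardy's inequality $\int|v|^2\rho\,d\rho\leq\int|v'|^2\rho^3\,d\rho$ and Kato's inequality give, for $u\in\W$,
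\begin{equation}\label{E:hardy}
\|u/\rho\|+\|u\|_{L^4}\leq C\big(\|\nabla'u\|+\|u\|_{L^2(Z_0)}\big).
\end{equation}
Here $\nabla'$ is any metric connection, and $C$ does not depend on it.

Let $\A$ be the space of imaginary $1$-forms $a\in\W$ with $d^*a=0$. The next lemma is where we need the full spectral gap of Theorem \ref{T:gap}.

\begin{lemma}\label{L:gauge}
On a capped cone the following hold.
\begin{enumerate}
\item[(a)] $\|a\|_\W\leq C\|da\|$ for all $a\in\A$.
\item[(b)] If $b$ is an imaginary $1$-form with $b\in L^2$ and $d^+b\in L^2$, then $b=a+i\,d\varphi$ for some $a\in\A$ and some real function $\varphi\in\W$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first claim that if $a\in L^2$, $d^*a=0$ and $d^+a\in L^2$, then $a\in\W$ and
\begin{equation}\label{E:ell}
\|a\|_\W\leq C\big(\|d^+a\|+\|a\|_{L^2(\{\rho\geq1/4\})}\big).
\end{equation}
Away from the vertex this is interior elliptic regularity. On the cone, write a $1$-form as $p\,dt+u$, where $u(t)$ is a $1$-form on $M$. The self-dual forms are those of the shape $dt\wedge v+*v$. So, up to constant factors, $(\rho^2d^*,d^+)$ is the operator $\partial_t+L$ on the cylinder, where
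\[ L(p,u)=(2p+\dv u,\ \curl u-dp). \]
The operator $L$ is elliptic and self-adjoint on $M$. By the Hodge decomposition its eigenvalues are the eigenvalues of $\curl$ on divergence free forms, the number $2$, and the numbers $1\pm\sqrt{1+\lambda}$ where $\lambda>0$ is an eigenvalue of $d^*d$ on functions. By Theorem \ref{T:gap}, none of them lies in $[0,1]$.

Let $\chi$ be a cutoff function supported in $\{\rho<1\}$ and equal to $1$ on $\{\rho\leq\frac12\}$. The $L^2$ norm of a $2$-form is conformally invariant, so the norm of $(\partial_t+L)(\chi a)$ in $L^2(\R\times M)$ is bounded by the right side of \eqref{E:ell}. As $L$ is invertible, the Fourier transform in $t$ shows that $\partial_t+L$ is an isomorphism $W^{1,2}(\R\times M)\to L^2(\R\times M)$. Let $y\in W^{1,2}$ solve $(\partial_t+L)y=(\partial_t+L)(\chi a)$. The component of $y-\chi a$ along an eigenvector of $L$ with eigenvalue $\nu$ has the form $ce^{-\nu t}$. It is square integrable on $(0,\infty)$. Since $a\in L^2(Z)$, it is also square integrable against $e^{2t}dt$ on $(-\infty,0)$. If $c\ne0$, this forces $0<\nu<1$, which is impossible. Hence $\chi a=y$, and the claim follows.

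For (a), by \eqref{E:ell} and Rellich's lemma it suffices to show that $d$ is injective on $\A$. If $da=0$ then $a=i\,d\varphi$, because $Z$ is simply connected. On the half-cylinder $\partial_t\varphi\in L^2$, so $\|\varphi(t)\|_{L^2(M)}\leq C(1+|t|^{1/2})$. Thus $\varphi\in\W$. By density and $d^*a=0$ we get $\|a\|^2=(a,i\,d\varphi)=0$.

For (b), note that \eqref{E:hardy} and the Poincar\'e inequality on $Z_0$ show that the forms $i\,d\varphi$ with $\varphi\in\W$ make up a closed subspace of $L^2$. Let $a$ be the component of $b$ orthogonal to this subspace, and apply the claim to $a$.
\end{proof}

We now turn to the Dirac operator, referring to \cite{Taubes} and \cite{HT} for the following standard facts. The canonical spin$^c$ structure of $Z$ has spinor bundles $\mathbb S^+=\mathbb C\oplus\Lambda^{0,2}$ and $\mathbb S^-=\Lambda^{0,1}$, and its determinant line is $\Lambda^{0,2}$. Let $\nabla$ be the connection on $\Lambda^{0,2}$ obtained by projecting $\bn$, and denote its curvature by $2F_0$. For an imaginary $1$-form $a$, a subscript $a$ will mean that an operator is coupled to the connection $d+a$. The Dirac operator for the determinant connection $\nabla+2a$ is
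\[ D_a(\alpha,\beta)=\sqrt2\,(\db_a\alpha+\db_a^*\beta). \]
We write $\Lambda$ for contraction with $\omega$.

We also need two facts from almost K\"ahler geometry, see \cite{AD}. The tensor $\bn\omega$ is a real section of $(\Lambda^{1,0}\otimes\Lambda^{2,0})\oplus(\Lambda^{0,1}\otimes\Lambda^{0,2})$, and
\begin{equation}\label{E:blair}
i\Lambda(2F_0)=\tfrac12s+\tfrac14|\bn\omega|^2 .
\end{equation}
For $\beta\in\Lambda^{0,2}$ we have $\bn\beta=\nabla\beta-\frac12G(\beta,\bn\omega)\otimes\omega$, where $G$ is extended complex bilinearly. By the first fact, $G(\beta,\bn\omega)$ is a $(1,0)$-form of squared length $\frac12|\bn\omega|^2|\beta|^2$. Contracting, we find that
\begin{equation}\label{E:N}
d_a^*\beta=\db_a^*\beta+N\beta,\qquad |\db_a^*\beta|=|\nabla_a^{1,0}\beta|,\qquad |N\beta|^2=\tfrac18|\bn\omega|^2|\beta|^2,
\end{equation}
where $N\colon\Lambda^{0,2}\to\Lambda^{1,0}$ is a bundle map. By homogeneity $|N|\leq C/\rho$, so $\nabla$ may be used in place of $\bn$ in the definition of $\W$.

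The usual Weitzenb\"ock formula controls the whole of $d_a\alpha$, but its cross term is too large to be absorbed using only \eqref{E:s}. The following variant keeps only $\partial_a\alpha$, and the cross term then completes an exact square.

\begin{lemma}\label{L:identity}
For $\Phi=(\alpha,\beta)\in\W$ and an imaginary $1$-form $a\in\W$, set
\[ \mathcal E_a(\Phi)=\|\partial_a\alpha-N\beta\|^2+\tfrac12\|\nabla_a\beta\|^2 . \]
Then
\[ \frac12\|D_a\Phi\|^2=\mathcal E_a(\Phi)+\frac14\int_Z s|\beta|^2-\int_Z(i\Lambda da)\Big(|\alpha|^2-\frac12|\beta|^2\Big)+2(\alpha\,da,\beta). \]
\end{lemma}

\begin{proof}
Every term is continuous on $\W$, so we may assume that $a$ and $\Phi$ are smooth and compactly supported. For a $(1,0)$-form $\xi$, the form $i\,\xi\wedge\bar\xi\wedge\omega$ is $|\xi|^2$ times the volume form. If $e$ is a section of a Hermitian line bundle with unitary connection $\nabla'$ and curvature $F'$, then Stokes' theorem applied to $\langle\nabla'e,e\rangle\wedge\omega$ therefore gives
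\[ \|(\nabla'e)^{1,0}\|^2-\|(\nabla'e)^{0,1}\|^2=\int(i\Lambda F')|e|^2 . \]
We apply this to $\alpha$ and to $\beta$. Using \eqref{E:blair} and \eqref{E:N}, we get
\begin{align}
\|\db_a\alpha\|^2&=\|\partial_a\alpha\|^2-\int(i\Lambda da)|\alpha|^2,\label{E:alpha}\\
\|\db_a^*\beta\|^2&=\frac12\|\nabla_a\beta\|^2+\|N\beta\|^2+\int\Big(\frac s4+\frac12\,i\Lambda da\Big)|\beta|^2 .\label{E:beta}
\end{align}
Also $(d_a\alpha,d_a^*\beta)=(\alpha\,da,\beta)$, which says that
\begin{equation}\label{E:cross}
(\db_a\alpha,\db_a^*\beta)=(\alpha\,da,\beta)-(\partial_a\alpha,N\beta).
\end{equation}
Now add \eqref{E:alpha}, \eqref{E:beta} and twice \eqref{E:cross}.
\end{proof}

\section{The Seiberg-Witten Equations and Tightness}

This section is devoted to the proof of the following theorem.

\begin{theorem}\label{T:tight}
If $M$ is closed and satisfies \eqref{E:hyp}, then $HM$ is tight.
\end{theorem}

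We suppose that $HM$ is overtwisted and work towards a contradiction. This assumption is used only in the next lemma. It rests on a theorem of Etnyre and Honda \cite{EH}: given a closed overtwisted contact $3$-manifold and any other closed contact $3$-manifold, there is a Stein cobordism with the first as its concave end and the second as its convex end.

\begin{lemma}\label{L:cap}
There is a capped cone $Z$ over $M$ which contains, outside the cone,
\begin{enumerate}
\item[(a)] a compact set $U\cong S^2\times D^2$ such that $c_1(Z)$ takes the value $2$ on $S^2\times\{0\}$,
\item[(b)] the supports of a $2$-dimensional space $\mathcal V$ of closed real $2$-forms which vanish on $U$ and satisfy $\int\eta\wedge\eta>0$ for $0\neq\eta\in\mathcal V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take two disjoint Darboux balls in the complement of an overtwisted disc. In each choose a Legendrian knot with Thurston-Bennequin number $3$, for instance a $(2,5)$ torus knot, and attach a Weinstein handle along it \cite{Weinstein}. The resulting cobordism contains two disjoint closed oriented surfaces of self-intersection $2$. Their Thom forms span $\mathcal V$.

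The convex end of this cobordism is still overtwisted, so we may follow it by a Stein cobordism to the standard $S^3$. The composite is built from $S^3$ by handles of index at least $2$, and so it is simply connected. After adding a piece of the symplectization of $S^3$, we close the convex end with the complement of a Darboux ball in a large $S^2\times S^2$. This complement contains a neighborhood $U$ of a sphere $S^2\times\{\mathrm{pt}\}$.

To the concave end we attach the negative end of the symplectization of $M$. Once $\omega$ is multiplied by a large constant, this end contains the cone. Finally we extend the almost complex structure of the cone to a compatible one on $Z$.
\end{proof}

We now set up the equations. Let $c$ denote Clifford multiplication. For $\Phi\in\mathbb S^+$, let $q(\Phi)$ be the imaginary self-dual form for which $c(q(\Phi))$ is the trace-free part of $\Phi\Phi^*$. Put $r=1+\max_{Z_0}|s|$. Fix a smooth function $h$ with $0\leq h\leq r$, such that $h=r$ on $Z_0$ and $h=0$ on $\{\rho\leq\frac14\}$. By \eqref{E:s},
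\begin{equation}\label{E:h}
\tfrac14s+h\geq\tfrac12h\qquad\text{on all of }Z.
\end{equation}
Let $\Phi_0=(1,0)$, which lies in $\W$, and set $\mu_0=F_0^+-h\,q(\Phi_0)$.

Modify $G$ in the interior of $U$ so that $U$ contains a Riemannian product $S^2\times S^1\times[0,1]$ with a round $S^2$. Let $G^{(\ell)}$ be the metric obtained by stretching this neck to length $\ell\geq1$. Fix a smooth function $\psi$ which equals $1$ on $U$ and vanishes on the cone. Given $\ell$ and $\eta\in\mathcal V$, we define for $0\leq\tau\leq1$
\[ G_\tau=(1-\tau)G+\tau G^{(\ell)},\qquad \mu_\tau=\big((1-\tau\psi)\mu_0+i\tau\eta\big)^{+_\tau}. \]
We identify the spinors and self-dual forms of $G_\tau$ with those of $G$ by means of the positive symmetric isometry between the two metrics. Let $D_{\tau,a}$ be the Dirac operator of $G_\tau$ with determinant connection $\nabla+2a$. Our equations for $(a,\Phi)\in\A\times\W$ are
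\begin{equation}\label{E:SW}
D_{\tau,a}\Phi=0,\qquad (F_0+da)^{+_\tau}=h\,q(\Phi)+\mu_\tau .
\end{equation}
The form $\mu_\tau-F_0^{+_\tau}$ has compact support and $\W\subset L^4$. So the solutions are the zeros of a map
\[ \mathcal F_\tau\colon\A\times\W(\mathbb S^+)\longrightarrow L^2(\mathbb S^-)\times L^2(i\Lambda^+), \]
which is smooth in all variables, including $\tau$. It is equivariant for the action of $S^1$ on spinors.

Solutions are smooth on $Z$. Indeed $a$ has small $L^4$ norm on small balls, so the first equation gives $\Phi\in W^{1,p}_{loc}$ for all $p<4$. The usual bootstrap then applies, since $(d^*,d^{+_\tau})$ is elliptic.

When $\tau=0$, and on the cone for every $\tau$, the second equation reads
\begin{equation}\label{E:SW0}
i\Lambda da=\frac h2\big(1-|\alpha|^2+|\beta|^2\big),\qquad (da)^{0,2}=\frac h2\,\bar\alpha\beta .
\end{equation}

\begin{lemma}\label{L:unique}
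The solutions for $\tau=0$ form the single $S^1$-orbit of $(0,\Phi_0)$.
\end{lemma}

\begin{proof}
Clearly $(0,\Phi_0)$ is a solution. Given any solution, put $x=|\alpha|^2-|\beta|^2-1$ and $y=|\beta|^2$. By \eqref{E:stokes} with $\xi=\omega$ we have $\int i\Lambda da=0$. We add this to the identity of Lemma \ref{L:identity} and substitute \eqref{E:SW0}, to find
\[ 0=\mathcal E_a(\Phi)+\int\Big(\frac s4+h\Big)y+\int h\Big(\frac12x^2+\frac54xy+y^2\Big). \]
The last quadratic form is positive definite. By \eqref{E:h} it follows that $\mathcal E_a(\Phi)=0$, and that $x=y=0$ wherever $h>0$. Hence $\beta\equiv0$ and $d^+a\equiv0$, so $a=0$ by Lemma \ref{L:gauge}. Now $\partial\alpha=\db\alpha=0$, and $\alpha$ is a constant of modulus one.
\end{proof}

On a closed manifold one would next prove injectivity of the linearization and appeal to the index theorem. Here the index depends on the spectral asymmetry of $M$, so we prove surjectivity directly.

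\begin{lemma}\label{L:regular}
The derivative of $\mathcal F_0$ at $(0,\Phi_0)$ is surjective, and its kernel is the tangent line to the $S^1$-orbit.
\end{lemma}

\begin{proof}
Write a tangent vector as $(a,(\alpha+i\varphi,\beta))$ with $\alpha$ and $\varphi$ real, and put $b=a+i\,d\varphi$. The linearized equations with right side $(k_1,k_2,k_3)\in L^2$ are
\begin{equation}\label{E:lin}
b^{0,1}+\db\alpha+\db^*\beta=k_1,\qquad i\Lambda db+h\alpha=k_2,\qquad (db)^{0,2}-\tfrac h2\beta=k_3 .
\end{equation}
We claim that this system has a unique distributional solution with $b\in L^2$ imaginary and $v=(\alpha,\beta)\in\W(\R\oplus\Lambda^{0,2})$.

An imaginary form satisfies $b^{1,0}=-\overline{b^{0,1}}$. The first equation therefore says that $b=b_v+b_*$, where $b_v$ and $b_*$ are the imaginary forms with
\[ b_v^{1,0}=\partial\alpha+\overline{\db^*\beta},\qquad b_*^{0,1}=k_1 . \]
For a test section $v'=(\alpha',\beta')$, integration by parts gives
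\[ 2(i\Lambda db,\alpha')-2(db,\beta')=2\big(b^{1,0},\ 2\partial\alpha'+\overline{\db^*\beta'}-N\beta'\big). \]
Call the right side $\Pi(b,v')$. It is a bounded bilinear form on $L^2\times\W$. The last two equations of \eqref{E:lin} are now equivalent to
\[ B(v,v')=2(k_2,\alpha')-2(k_3,\beta')-\Pi(b_*,v')\qquad\text{for all }v'\in\W, \]
where $B(v,v')=\Pi(b_v,v')+2(h\alpha,\alpha')+(h\beta,\beta')$.

Put $\gamma=\overline{\db^*\beta}$. Expanding both sides shows that
\[ \Pi(b_v,v)=\|2\partial\alpha+\gamma-N\beta\|^2+\|\gamma\|^2-\|N\beta\|^2+2(\partial\alpha,\gamma+N\beta). \]
As $\alpha$ is real, the last term vanishes by \eqref{E:cross} with $a=0$. Then \eqref{E:beta} gives
\[ B(v,v)=\|2\partial\alpha+\gamma-N\beta\|^2+\frac12\|\nabla\beta\|^2+\int\Big(\frac s4+h\Big)|\beta|^2+2\int h\alpha^2 . \]
By \eqref{E:h} and \eqref{E:hardy}, this controls $\|\beta\|_\W^2$, and hence $\|\gamma\|^2$ and $\|N\beta\|^2$. It therefore controls $\|d\alpha\|^2=2\|\partial\alpha\|^2$, and so $\|\alpha\|_\W^2$. Thus $B$ is coercive, and the claim follows from the Lax-Milgram theorem.

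The solution of \eqref{E:lin} has $d^+b\in L^2$. By Lemma \ref{L:gauge}(b) we can write $b=a+i\,d\varphi$ with $a\in\A$ and $\varphi\in\W$, which proves surjectivity. An element of the kernel has $v=0$ and $b=0$. Then $da=0$, so $a=0$ and $\varphi$ is constant.
\end{proof}

To handle the other values of $\tau$, fix smooth functions $\chi_1,\chi_2$ with $\chi_1^2+\chi_2^2=1$, such that $\chi_1=1$ on $\{\rho\leq\frac12\}$ and $\chi_1=0$ on $\{\rho\geq\frac34\}$. We shall apply Lemma \ref{L:identity} to $\chi_1\Phi$. To $\chi_2\Phi$ we shall apply the Weitzenb\"ock formula
\begin{equation}\label{E:weitz}
D_{\tau,a}^*D_{\tau,a}=\nabla_{\tau,a}^*\nabla_{\tau,a}+\tfrac14s_\tau+c\big((F_0+da)^{+_\tau}\big),
\end{equation}
where $\nabla_{\tau,a}$ is the spin$^c$ connection and $s_\tau$ is the scalar curvature of $G_\tau$.

\begin{lemma}\label{L:fredholm}
For all $\tau$, the derivative of $\mathcal F_\tau$ at every point is Fredholm of index $1$.
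\end{lemma}

\begin{proof}
By Lemma \ref{L:identity} and \eqref{E:s}, we have $\mathcal E_0(\chi_1\Phi)\leq\frac12\|D_{\tau,0}(\chi_1\Phi)\|^2$. With \eqref{E:hardy} this bounds $\chi_1\beta$ in $\W$ and so bounds $\partial(\chi_1\alpha)$ in $L^2$. Then \eqref{E:alpha} and \eqref{E:hardy} bound $\chi_1\alpha$ in $\W$. Using \eqref{E:weitz} for $\chi_2\Phi$, we arrive at
\begin{equation}\label{E:garding}
\|\Phi\|_\W\leq C\big(\|D_{\tau,0}\Phi\|+\|\Phi\|_{L^2(Z_0)}\big).
\end{equation}
By this and Lemma \ref{L:gauge}(a), the operators $(a,\Phi)\mapsto(D_{\tau,0}\Phi,d^{+_\tau}a)$ have closed range and finite dimensional kernel. Each derivative of $\mathcal F_\tau$ differs from this operator by multiplication by $L^4$ sections, which is compact. The index of a semi-Fredholm operator is locally constant and is unchanged by compact perturbations (\cite{Kato}, IV.5). By Lemma \ref{L:regular} it equals $1$.
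\end{proof}

\begin{lemma}\label{L:energy}
For $\eta$ in a fixed bounded subset of $\mathcal V$, every solution of \eqref{E:SW} satisfies
\[ \mathcal E_a(\chi_1\Phi)+\|\nabla_{\tau,a}(\chi_2\Phi)\|^2+\frac1{16}\int h|\Phi|^4\leq C, \]
where the norms are those of $G_\tau$ and $C$ is independent of $\tau$. For $\tau=1$, the constant can also be chosen independent of $\ell$.
\end{lemma}

\begin{proof}
The first equation gives $|D_{\tau,a}(\chi_j\Phi)|=|d\chi_j||\Phi|$. On the cone, \eqref{E:SW0} gives
\begin{align*}
-(i\Lambda da)&\big(|\alpha|^2-\tfrac12|\beta|^2\big)+2\operatorname{Re}\langle\alpha\,da,\beta\rangle\\
&=h\big(\tfrac12|\alpha|^4+\tfrac14|\alpha|^2|\beta|^2+\tfrac14|\beta|^4-\tfrac12|\alpha|^2+\tfrac14|\beta|^2\big)\geq h\big(\tfrac18|\Phi|^4-\tfrac12|\Phi|^2\big).
\end{align*}
We also have $\langle c(q(\Phi))\Phi,\Phi\rangle=\frac12|\Phi|^4$. Adding Lemma \ref{L:identity} for $\chi_1\Phi$ to the integrated form of \eqref{E:weitz} for $\chi_2\Phi$, and using \eqref{E:s}, we get
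\[ \mathcal E_a(\chi_1\Phi)+\|\nabla_{\tau,a}(\chi_2\Phi)\|^2+\frac18\int h|\Phi|^4\leq\int P|\Phi|^2, \]
where
\[ P=\tfrac12|d\chi_1|^2+|d\chi_2|^2+\tfrac12h\chi_1^2+\chi_2^2\big(\tfrac14\max(-s_\tau,0)+|c(\mu_\tau)|\big). \]
Since $h=r$ on the supports of $d\chi_1$ and $\chi_2$, the function $P$ is at most a constant multiple of $h$. Now $P|\Phi|^2\leq\frac1{16}h|\Phi|^4+4P^2/h$ where $h>0$, so it is enough to bound $\int_{h>0}P^2/h$. For fixed $\ell$ this is bounded uniformly in $\tau$. When $\tau=1$, the function $P$ vanishes on the neck, where $s_1>0$ and $\mu_1=0$. Off the neck nothing depends on $\ell$.
\end{proof}

\begin{lemma}\label{L:compact}
For fixed $\ell$ and $\eta$, the set of solutions $(\tau,a,\Phi)$ of \eqref{E:SW} is compact in $[0,1]\times\A\times\W$.
\end{lemma}

\begin{proof}
We first show that the set is bounded. Lemma \ref{L:energy} bounds $\|\Phi\|_{L^2(Z_0)}$ and $\|d^{+_\tau}a\|$. So $a$ is bounded in $\W$ by Lemma \ref{L:gauge}(a). The bound on $\mathcal E_a(\chi_1\Phi)$, together with \eqref{E:hardy}, bounds $\nabla_a(\chi_1\beta)$, $N(\chi_1\beta)$ and $\partial_a(\chi_1\alpha)$ in $L^2$. Then \eqref{E:alpha}, \eqref{E:SW0} and the bound on $\int h|\Phi|^4$ give a bound for $\db_a(\chi_1\alpha)$. By \eqref{E:hardy}, $\Phi/\rho$ is bounded in $L^2$ and $\Phi$ is bounded in $L^4$. As $a$ is bounded in $L^4$, it follows that $\Phi$ is bounded in $\W$.

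Now take a sequence of solutions $(\tau_j,a_j,\Phi_j)$. After passing to a subsequence, $\tau_j$ converges, and $\Phi_j$ converges weakly in $\W$ and strongly in $L^2_{loc}$. By \eqref{E:weitz} and \eqref{E:SW}, on $\{\rho\geq\frac18\}$ we have $d^*d|\Phi_j|^2\leq C|\Phi_j|^2$ for the metric $G_{\tau_j}$. The mean value inequality then bounds $\Phi_j$ uniformly on the support of $h$. Hence $h\,q(\Phi_j)$ converges in $L^2$. The second equation and Lemma \ref{L:gauge}(a) show that $a_j$ converges in $\W$, and so in $L^4$. Multiplication by the limit is compact, so $c(a_j)\Phi_j$ converges in $L^2$. The first equation and \eqref{E:garding} now show that $\Phi_j$ converges in $\W$.
\end{proof}

\begin{lemma}\label{L:choice}
We can choose $\ell$ and $\eta$ so that \eqref{E:SW} has no solution with $\tau=1$ and no solution with $\Phi=0$.
\end{lemma}

\begin{proof}
We take $\eta$ in a fixed ball of $\mathcal V$. By Theorem \ref{T:gap} and Poincar\'e duality, $H^2(M;\R)=0$. So there is a closed compactly supported imaginary form $F_c$ that equals $F_0$ outside the cone. Given a solution with $\tau=1$, put $F=F_c+da$. In the metric $G^{(\ell)}$,
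\[ F^+=h\,q(\Phi)+\big(\mu_1+(F_c-F_0)^+\big). \]
The term in parentheses has compact support, vanishes on $U$ and does not depend on $\ell$. By Lemma \ref{L:energy}, $\|F^+\|$ is bounded independently of $\ell$. By \eqref{E:stokes} we have $\|F\|^2=2\|F^+\|^2+\int F_c\wedge F_c$, so the same is true of $\|F\|$. However, the integral of $F$ over each sphere $S^2\times\{\mathrm{pt}\}$ in the neck has modulus $2\pi$, by Lemma \ref{L:cap}(a). So $\|F\|^2$ is at least a fixed positive multiple of $\ell$. For large $\ell$ there is therefore no solution with $\tau=1$, and we fix such an $\ell$.

The operators $d^{+_\tau}\colon\A\to L^2$ are injective with closed range. Thus the orthogonal projections $\pi_\tau$ onto the complements of their ranges depend smoothly on $\tau$. The linear map $\eta\mapsto\pi_\tau(i\eta^{+_\tau})$ is injective on $\mathcal V$. Indeed, if $i\eta^{+_\tau}=d^{+_\tau}a$ then the real form $\eta+i\,da$ is anti-self-dual. By \eqref{E:stokes} this gives $\int\eta\wedge\eta\leq0$, so $\eta=0$.

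By Lemma \ref{L:unique}, a solution with $\Phi=0$ must have $\tau>0$. It exists only if
\[ \pi_\tau(i\eta^{+_\tau})=\tau^{-1}\pi_\tau\big(F_0-(1-\tau\psi)\mu_0\big)^{+_\tau}. \]
Applying a smooth family of left inverses, we see that such $\eta$ all lie on a single smooth curve $(0,1]\to\mathcal V$. Since $\dim\mathcal V=2$, we can choose $\eta$ in our ball and off this curve.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:tight}]
Choose $\ell$ and $\eta$ as in Lemma \ref{L:choice}. The maps $\mathcal F_\tau$ define a smooth section of a Hilbert bundle over
\[ [0,1]\times\big(\A\times(\W\setminus\{0\})\big)/S^1 . \]
This section is Fredholm of index $1$ by Lemma \ref{L:fredholm}. Its zero set is compact by Lemmas \ref{L:compact} and \ref{L:choice}. Over $\tau=1$ it has no zeros. Over $\tau=0$ it has exactly one zero, which is transverse, by Lemmas \ref{L:unique} and \ref{L:regular}.

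Fredholm maps are locally proper. So a small finite rank perturbation, supported near the zero set and away from $\tau=0$ and $\tau=1$, makes the section transverse while keeping the zero set compact (\cite{Smale}; see also \cite{DK}, section 4.3). The perturbed zero set is a compact $1$-manifold with exactly one boundary point, which is impossible. Hence $HM$ is not overtwisted.
\end{proof}

\section{The Sphere Theorem and its Sharpness}

We can now assemble the main result.

\begin{theorem}[Sphere Theorem]\label{T:sphere}
Let $M$ be a closed contact subRiemannian $3$-manifold. Suppose that there is a constant $\sigma>0$ such that at every point
\[ K\geq4\sigma+\frac{|A|^2}{\sigma}. \]
Then $\pi_1(M)$ is finite, and the universal cover of $(M,HM)$ is contactomorphic to the standard contact sphere.
\end{theorem}

\begin{proof}
By Remark \ref{R:scale} we may assume that $\sigma=1$. By Corollary \ref{C:finite} the universal cover is $S^3$. It is closed and satisfies \eqref{E:hyp}, so the lifted contact structure is tight by Theorem \ref{T:tight}. Every tight contact structure on $S^3$ is contactomorphic to the standard one \cite{El92}.
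\end{proof}

\begin{corollary}\label{C:pinch}
The conclusion of Theorem \ref{T:sphere} holds if $M$ is closed and there is a constant $k>0$ with $K\geq k$ and $|A|\leq k/4$.
\end{corollary}

\begin{proof}
Take $\sigma=k/8$.
\end{proof}

\begin{corollary}\label{C:riem}
The conclusion of Theorem \ref{T:sphere} holds for a closed contact metric $3$-manifold if either $S\geq6$ or $\bRc\geq g$.
\end{corollary}

\begin{proof}
The first condition is the case $\sigma=1$. Under the second, Lemma \ref{L:scalar} gives $|A|^2\leq\frac12$ and $2K-4=S-\bRc(T,T)\geq2$. So Corollary \ref{C:pinch} applies with $k=3$.
\end{proof}

\begin{remark}
The functions $K$ and $|A|$ do not depend on the orientation of $HM$. By passing to a double cover, Theorem \ref{T:sphere} and Corollary \ref{C:pinch} extend to contact structures that are not orientable.
\end{remark}

Each half of the conclusion fails as soon as the constants are relaxed.

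\begin{theorem}\label{T:sharp}
For every $\varepsilon>0$ there is a contact subRiemannian structure on $S^1\times S^2$, and an overtwisted one on $S^3$, for which $K$ is constant and
\[ K\geq8-\varepsilon,\qquad |A|\leq2,\qquad S\geq6-2\varepsilon . \]
Thus the constant $1/4$ in Corollary \ref{C:pinch} and the constant $6$ in Corollary \ref{C:riem} are optimal, both for finiteness of $\pi_1(M)$ and for tightness.
\end{theorem}

\begin{proof}
The bound on $S$ follows from the other two bounds and Lemma \ref{L:scalar}. We shall close up Example \ref{X:toric} at both ends of the interval.

Fix a smooth $\chi\colon\R\to[0,1]$ that vanishes on $(-\infty,\frac12]$ and equals $1$ on $[1,\infty)$. For $k$ near $8$ and small $\delta>0$, set $Q(z)=2\chi(z/\delta)$ and solve
\[ m''=-(k-2Q)m,\qquad m(0)=0,\quad m'(0)=1 . \]
Let $z_0$ be the first zero of $m'$, which is near $\pi/4$. Restrict $Q$ and $m$ to $[0,z_0]$ and extend them to $[0,2z_0]$ by even reflection in $z_0$. The extensions are smooth, and $Q$ vanishes near both endpoints. Now solve \eqref{E:toric} with $\theta(0)=dx$ and $\zeta(0)=dy$. The form $\theta\wedge\zeta$ is constant, so we obtain a structure on $(0,2z_0)\times\R^2$ with $K=k$ and $|A|\leq2$.

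Near $z=0$ we have $m=\sin(\sqrt kz)/\sqrt k$ and $\theta=dx+2(\int_0^zm)\,dy$, and the horizontal metric is $dz^2+m^2dy^2$. If $(z,y)$ are taken as polar coordinates, these extend smoothly across $z=0$. The same holds at the other end, with radial coordinate $2z_0-z$ and with $\theta(2z_0)$ and $-\zeta(2z_0)$ in place of $dx$ and $dy$. Let $v_0=2\pi\partial_y$, and define $v_1\in\R^2$ by
\[ \theta(2z_0)(v_1)=0,\qquad \zeta(2z_0)(v_1)=-2\pi . \]
Suppose that $v_0$ and $v_1$ are primitive vectors of a lattice $\Gamma$. We then get a smooth closed contact subRiemannian manifold from $[0,2z_0]\times\R^2/\Gamma$, by collapsing the circles in direction $v_0$ at one end and those in direction $v_1$ at the other. If $v_0$ and $v_1$ are independent, we let them generate $\Gamma$ and obtain $S^3$. If $v_1=v_0$, any such lattice gives $S^1\times S^2$.

To see which case occurs, put $p=\theta(\partial_y)$ and $u=\zeta(\partial_y)$. Then
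\[ p'=2mu,\qquad u'=-\frac{2Q}{m}\,p,\qquad p(0)=0,\quad u(0)=1 . \]
The pair $(p(2z_0-z),-u(2z_0-z))$ solves the same differential equations. Evaluating the constant Wronskian of the two solutions at $z_0$ and at $2z_0$ gives
\begin{equation}\label{E:wronski}
p(2z_0)=2p(z_0)u(z_0).
\end{equation}
On $[0,z_0]$ the function $u$ satisfies the Volterra equation
\[ u(z)=1-\int_0^z\Big(\int_{z_1}^z4Q(z_2)\frac{m(z_1)}{m(z_2)}\,dz_2\Big)u(z_1)\,dz_1 . \]
Its kernel is uniformly bounded, because $m$ is increasing on this interval. By dominated convergence, $p(z_0)$ and $u(z_0)$ are continuous in $(k,\delta)$ up to and including $\delta=0$, where we set $Q\equiv2$.

For $\delta=0$ put $\kappa=\sqrt{k-4}$. Then $m=\sin(\kappa z)/\kappa$, $z_0=\pi/(2\kappa)$ and $(mu')'=-8mu$. The function $\cos\kappa z$ solves the last equation with $2\kappa^2$ in place of $8$. Green's identity gives
\[ u(z_0)=2(k-8)\int_0^{z_0}m\,u\cos\kappa z\,dz . \]
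When $k=8$, we have $u=\cos2z$ and $p=\frac14\sin^22z$. So for $k$ near $8$, the number $u(z_0)$ has the sign of $k-8$ and $p(z_0)>0$. We may assume that $\varepsilon$ is small. By continuity we can then fix $\delta>0$ such that $u(z_0)>0$ for $k=8+\varepsilon$, while $u(z_0)<0<p(z_0)$ for $k=8-\varepsilon$.

For some intermediate value of $k$ we have $u(z_0)=0$. The two solutions above then coincide, so $p(2z_0)=0$ and $u(2z_0)=-1$. Thus $v_1=v_0$, and we obtain $S^1\times S^2$.

For $k=8-\varepsilon$, formula \eqref{E:wronski} gives $p(2z_0)<0$. So $v_0$ and $v_1$ are independent, and we obtain $S^3$. Moreover $p$ vanishes at some $z_*\in(z_0,2z_0)$. The embedded disc $\{x=0,\ z\leq z_*\}$ is tangent to $\ker\theta$ along its boundary, so this structure is overtwisted.
\end{proof}

\begin{remark}
The limiting case $k=8$, $\delta=0$ explains the weights chosen in Lemma \ref{L:bochner}. There the form $\cos2z\,\theta-\frac12\sin2z\,e^2$ is harmonic, and it makes every term of the Bochner formula vanish. However, the torsion is discontinuous along the two core circles. The last step in the proof of Theorem \ref{T:gap} shows that such a singularity cannot be avoided.
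\end{remark}

These results have definite limits. We have assumed that $M$ is closed, and we obtain neither a diameter estimate nor a compactness theorem for complete manifolds. The proof of tightness is special to dimension three. Our hypothesis is also of a different kind from the pinching conditions of \cite{EKM} and \cite{GH}, and we do not claim that it follows from them. It is natural to ask whether every contact metric of positive Ricci curvature on a closed $3$-manifold is tight. Corollary \ref{C:riem} answers this when the Ricci curvature is at least half that of the round sphere. By Theorem \ref{T:sharp}, a full answer would have to use more than positivity of the scalar curvature.

\end{document}
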